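\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\ii}{\mathrm{i}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Isolated curves of large genus on the quintic threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth isolated curves of degree $d$ and genus $g$ on a general quintic threefold for all $d\ge 500(g+1)^{2/3}$, and show that the exponent $2/3$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

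In 1983 Clemens proved that a general quintic threefold $X\subset\PP^4$ contains smooth rational curves $C$ of unbounded degree that are \emph{isolated}, meaning that $H^0(\sN_{C/X})=0$ \cite{Cl}. Katz obtained such curves in every degree \cite{Ka2}. As the expected dimension of the Hilbert scheme of curves on $X$ is always zero, one would like to know which degrees $d$ and genera $g$ occur for smooth isolated curves \cite[Problem 1.1]{Yu2}. Knutsen found examples for $g\le 22$ \cite{Kn}, and Yu added further ones, of genus up to $29$, on Calabi--Yau complete intersections \cite{Yu1}. For any fixed genus and all sufficiently high degrees, Zahariuc constructed rigid stable maps with smooth source \cite{Za}, and Ran constructed rigid curves \cite{Ra}. We know of no earlier examples for which $g/d$ is unbounded. In the other direction, Yu showed that $g\le (d^2-3d+10)/10$ for $d\ge144$ \cite{Yu2}.

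Here we solve this problem for the quintic up to a constant factor. All pairs with $g+1\le (d/500)^{3/2}$ occur (Theorem \ref{main}), and no pair with $g>1+d\lceil\sqrt{6d/5}\,\rceil$ does (Proposition \ref{bound}).

Our method is to write down a rigid nodal curve on a reducible quintic and to deform both. Degenerations of this kind were used for lines by Katz \cite{Ka1} and Nishinou \cite{Ni}, and for other curves in \cite{Za,Ra}. The idea of placing rational components in the fibers of two fibrations, so that matching them becomes linear algebra on the dual graph, appears in \cite{Za}. To obtain large genus we add a component of degree $3k^2$ and genus about $2k^3$. It satisfies an analogue of the condition $H^0(\sN(-2))=0$ that Ellingsrud and Hirschowitz studied for space curves \cite{EH}. Its points on a hyperplane have roots of unity as coordinates, and this allows a single chain of $O(k^2)$ lines and conics to hold it in place.

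Section \ref{deg} sets up the degeneration and Section \ref{curve} contains the nodal curve. We lift it to a general quintic in Section \ref{lift}. The upper bound follows in Section \ref{genus}.

\section{The degeneration}\label{deg}

We work over $\CC$, with coordinates $(v:w:u_1:u_2:u_3)$ on $\PP^4$. Let $W$ be the Segre cubic defined by
\[
 f=u_1u_2u_3-v\bigl(u_1u_2+u_2u_3+u_3u_1+w(u_1+u_2+u_3)+w^2\bigr).
\]
It is parameterized by the map $\varphi\colon(\PP^1)^3\dashrightarrow W$,
\[
 \varphi(x,y,z)=(1:xyz-1:1+x+xy:1+y+yz:1+z+zx),
\]
which is given by forms of degree $(1,1,1)$ and satisfies
\begin{equation}\label{inv}
 u_1+w=xu_2,\quad u_2+w=yu_3,\quad u_3+w=zu_1,\quad v+w=xyz\,v .
\end{equation}
These formulas are invariant under simultaneous cyclic permutation of $x,y,z$ and $u_1,u_2,u_3$. Let $U\subset(\PP^1)^3$ be the open set that consists of the points of $(\CC^*)^3$ outside the curve $\{xyz=1,\ 1+x+xy=0\}$, and of the points with exactly one coordinate in $\{0,\infty\}$ and no coordinate equal to $-1$.

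\begin{lem}
The map $\varphi$ identifies $U$ with an open subset of $W$.
\end{lem}

\begin{proof}
If two of the $u_i$ vanish at a point of $(\CC^*)^3$, then by \eqref{inv} so do $w$ and the third, and the point lies on the excluded curve. For $x=0$ and $x=\infty$ the image is $(1:-1:1:1+y+yz:1+z)$ and $(0:yz:1+y:0:z)$ respectively, so $u_1u_3\neq0$. Hence near every point of $\varphi(U)$ the first three equations of \eqref{inv} express two of the coordinates as invertible regular functions, and the last one gives the third. This defines an inverse of $\varphi$.
\end{proof}

For $c\in\CC^*$ let $H_c$ be the hyperplane $w=(c-1)v$. It cuts $U$ in the surface $xyz=c$, on which we use $x,y$ as coordinates. All $H_c$ contain the plane $\Pi=\{v=w=0\}$.

\begin{lem}\label{plane}
Let $x\in\CC^*\setminus\{-1\}$, and let $E\subset H_c$ be the plane $u_1+w=xu_2$. Then $W\cap E$ is the union of the line $u_2=0$ and a smooth conic $K$ parameterized by $y\mapsto\varphi(x,y,c/xy)$. Suppose that a curve of degree $e$ in $E$ meets $K$ in the points $y_1,\dots,y_{2e}\in\CC^*$, and meets $\Pi$ in the points $u_2/u_3=\eta_1,\dots,\eta_e$. Then
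\[
 y_1\cdots y_{2e}=\Bigl(-\frac{c(1+x)}{x}\Bigr)^{e}\eta_1\cdots\eta_e .
\]
Conversely, for $e\le2$, distinct points satisfying this equation lie on a unique curve of degree $e$.
\end{lem}

\begin{proof}
In the coordinates $(u_2:u_3:v)$ of $E$ the parameterization is
\[
 \bigl(y^2+(1+c/x)y\;:\;y+c(1+x)/x\;:\;y\bigr).
\]
The three entries are linearly independent, so $K$ is a smooth conic. The cubic $f$ vanishes on $K$ and on the line $u_2=0$, but not on $E\cap\Pi$. If $P$ is a form of degree $e$, its pullback has leading coefficient $P(1,0,0)$ and constant term $(c(1+x)/x)^eP(0,1,0)$. Comparing with the roots of $P(\eta,1,0)$ gives the equation. For the converse take the line through $y_1,y_2$, or the conic through $y_1,\dots,y_4,\eta_1$.
\end{proof}

Given parameters $\xi,\beta,c\in\CC^*$ and $\lambda_0,\lambda_1,\lambda_2\in\CC$, we put $\gamma_1=2$, $\gamma_2=2\xi$ and
\begin{align*}
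 L&=u_1+w-\beta u_2, & A&=cu_1+u_2+u_3+\lambda_0v,\\
 M&=u_2+w-2u_3, & B_j&=u_1+u_2+\gamma_ju_3+\lambda_jv\quad(j=1,2).
\end{align*}
With $F=LMAB_1B_2$, our family of quintics is
\[
 \sX=\bigl\{f\cdot w\cdot(w-(c-1)v)=tF\bigr\}\subset\PP^4\times\CC .
\]
For $c\ne1$ its fiber over $t=0$ is $X_0=W\cup H_1\cup H_c$. The form $L$ vanishes on the line $\ell=\{u_1+w=u_2=0\}\cap H_1$, and $M$ vanishes on the line $\ell'=\{u_2+w=u_3=0\}\cap H_c$.

A \emph{black piece of value $x$} is a line or conic in the plane $u_1+w=xu_2$ of $H_1$. Its \emph{marked points} are its points on $K$, and we record their $y$-coordinates. A \emph{white piece of value $y$} is a line in the plane $u_2+w=yu_3$ of $H_c$. Its marked points are defined by the cyclically permuted Lemma \ref{plane}, and we record their $x$-coordinates. We use the following types.
\[
\begin{array}{llll}
\text{type}&\text{piece}&\text{meets $\Pi$ in the zeros of}&\text{equation}\\ \hline
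(B_j)&\text{black line}&B_j&x\,y_1y_2=\gamma_j\\
(Q)&\text{black conic}&B_1B_2&x^2y_1y_2y_3y_4=4\xi\\
(A)&\text{white line}&A&y\,x_1x_2=1\\
(L)&\text{white line}&L&(1+y)\,x_1x_2=-c\beta
\end{array}
\]
The equations are those of Lemma \ref{plane}. Indeed, in a black plane the zero of $B_j$ on $\Pi$ has $u_2/u_3=-\gamma_j/(1+x)$. In a white plane the zeros of $A$ and $L$ on $\Pi$ have $u_3/u_1=-c/(1+y)$ and $1/(\beta y)$, and $z=c/xy$ at the marked points.

Finally, a \emph{bridge} is a line $\varphi(\{(x,y)\}\times\PP^1)\subset W$. It joins the point $(x,y)$ of $W\cap H_1$ to the point $(x,y)$ of $W\cap H_c$.

\section{The curve}\label{curve}

Let $\mu$ be the M\"obius transformation with $1\mapsto\ii\mapsto-\ii\mapsto1$, where $\ii^2=-1$. It has order $3$ and preserves the unit circle. For $k\ge1$ we consider
\[
 C=\{y^k=\mu(x^k),\ z^k=\mu^2(x^k)\}\subset(\PP^1)^3 .
\]
Put $m=3k^2$, and let $\zeta$ be a primitive $4k$-th root of unity.

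\begin{lem}\label{core}
The curve $C$ is smooth and connected, lies in $U$, and has degree $m$ and genus $2k^3-3k^2+1$. It meets $xyz=1$ transversally in $m$ points $p_1,\dots,p_m$, whose coordinates are powers of $\zeta$. The bundle $\sN_C(-1,-1,-1)$ has no cohomology.
\end{lem}

\begin{proof}
We have $C=\pi^{-1}(C_0)$, where $\pi(x,y,z)=(x^k,y^k,z^k)$ and $C_0=\{(s,\mu(s),\mu^2(s))\}$. The map $\mu$ commutes with inversion in the unit circle. If it sent $0$ or $\infty$ into $\{0,\infty\}$, it would therefore be a rotation of order $3$, which it is not. So at a point of $C_0$ with one coordinate in $\{0,\infty\}$, the other two lie in $\CC^*$ and off the unit circle. It follows that $C$ is smooth. It is connected because the inertia groups generate the Galois group of $C\to C_0$. Each coordinate has degree $k^2$ on $C$, and the Hurwitz formula gives $2g(C)-2=-2k^3+6(k^3-k^2)$.

Over each of the points $(1,\ii,-\ii)$, $(\ii,-\ii,1)$, $(-\ii,1,\ii)$ of $C_0$ there are $k^2$ points with $xyz=1$. These account for the whole intersection number. If one of them satisfied $1+x+xy=0$, then $x=y=z$ would be a cube root of unity, whereas $x^k\ne y^k$. Hence $C\subset U$.

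Finally, $\sN_C=\pi^*\sN_{C_0}$ with $\sN_{C_0}=\sO_{\PP^1}(2)^{\oplus2}$, and $\pi_*\sO(-1,-1,-1)=\sO(-1,-1,-1)^{\oplus k^3}$. So $\pi_*\sN_C(-1,-1,-1)$ is a sum of copies of $\sO_{\PP^1}(-1)$.
\end{proof}

For a curve $C'$ near $C$ and for $c$ near $1$, let $q_i$ and $q_i'$ be the points of $C'$ near $p_i$ with $xyz=1$ and $xyz=c$ respectively.

\begin{lem}\label{pin}
The Hilbert scheme is smooth at $C$, and for $c$ near $1$ the $2m$ functions $x(q_i)$ and $x(q_i')y(q_i')$ are local coordinates on it.
\end{lem}

\begin{proof}
By Lemma \ref{core} we have $H^1(\sN_C)=0$, and evaluation identifies $H^0(\sN_C)$ with $\bigoplus_i T_{p_i}\{xyz=1\}$. This is the claim for $c=1$, where $q_i=q_i'$. The condition is open in $c$.
\end{proof}

\begin{lem}\label{exp}
There are $2m$ distinct integers $a_i,b_i\in[1,12k^2]$ with $\zeta^{a_i}=x(p_i)$ and $\zeta^{b_i}=z(p_i)$, such that the $m$ sums $a_i+b_i$ are distinct.
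\end{lem}

\begin{proof}
A given value of $x$, $y$ or $z$ is taken by at most $k$ of the $p_i$. So we can choose distinct $a_i$ in $[1,4k^2]$. For each $b_i$ there are $2k$ candidates in $(4k^2,12k^2]$. At most $k-1$ of them have been used before. At most $k-1$ repeat an earlier sum, because $a_i+b_i$ determines $y(p_i)$.
\end{proof}

Now fix integers $k,h\ge0$, $0\le r\le11$ and $N\ge12k^2+8h+11$. By a \emph{pair} we mean one of the $(a_i,b_i)$ or one of
\[
 (12k^2+8l-4,\ 12k^2+8l),\qquad l=1,\dots,h .
\]
The entries of all pairs are distinct, and so are their sums. We take $\xi$ near $\zeta$ and $c$ near $1$. If $k=0$, we put $m=0$, omit the core below and impose no closeness condition on $\xi$. Our curve $Z\subset X_0$ consists of four kinds of components.

\smallskip
\emph{The core} is the curve $C'\subset W$ near $C$ with
\[
 x(q_i)=\xi^{a_i},\qquad x(q_i')y(q_i')=\xi^{-b_i}.
\]
It exists by Lemma \ref{pin}, and depends holomorphically on $\xi$ and $c$.

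\smallskip
\emph{The cross pieces} are white lines of type $(A)$, one for each pair. For $(a_i,b_i)$ the value is $y(q_i')$, and the marked points are $q_i'$ and $x=\xi^{b_i}$. For the other pairs $(a,b)$ the value is $\xi^{-a-b}$, and the marked points are $x=\xi^a$ and $x=\xi^b$. If $c=1$, the second description applies to all pairs.

\smallskip
\emph{The chain} consists of pieces $D_0,\dots,D_{6N+3}$. For even $n$ the piece $D_n$ is black of value $x_n$, and for odd $n$ it is white of value $y_n$. The types are as follows.
\[
\begin{array}{c|cccccc}
n\bmod 6&0&1&2&3&4&5\\ \hline
\text{type}&(B_1)&(A)&(B_1)\text{ or }(Q)&(A)&(B_2)&(L)
\end{array}
\]
Two marked points of $D_n$ are given by the values of $D_{n-1}$ and $D_{n+1}$, where we set $y_{-1}=2$ and $x_{6N+4}=\beta$. The piece $D_{6j+2}$ is a conic if and only if $j$ is an entry of a pair or $j>N-r$. Its other two marked points are then $y=2$ and $y=y_j^*$, where $y_j^*$ is
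\begin{itemize}
\item $y(q_i)$, if $j=a_i$;
\item the value of the corresponding cross piece, if $j$ is any other entry of a pair;
\item a zero of $A$ on $K$, if $j>N-r$.
\end{itemize}

The equations of the pieces determine the values. For $n\not\equiv2\bmod3$ they read
\begin{align*}
 x_{6j}\,y_{6j-1}y_{6j+1}&=2, & y_{6j+1}\,x_{6j}x_{6j+2}&=1,\\
 x_{6j+4}\,y_{6j+3}y_{6j+5}&=2\xi, & y_{6j+3}\,x_{6j+2}x_{6j+4}&=1 .
\end{align*}
We may replace the two on the left by
\begin{equation}\label{forward}
 y_{6j-1}=2x_{6j+2},\qquad y_{6j+5}=2\xi x_{6j+2}.
\end{equation}
Starting from $y_{-1}=2$, these give $x_{6j+2}=\xi^j$ and $y_{6j-1}=2\xi^j$. The remaining values are found backwards from $x_{6N+4}=\beta$. The equations of $D_{6j+3}$, $D_{6j+2}$, $D_{6j+1}$ and $D_{6j-1}$ yield in turn $y_{6j+3}$, $y_{6j+1}$, $x_{6j}$ and $x_{6j-2}$. By induction,
\begin{equation}\label{back}
 x_{6j+4},\,y_{6j+1}\in\CC^*\beta^{N+1-j},\qquad x_{6j},\,y_{6j+3}\in\CC^*\beta^{-(N+1-j)},
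\end{equation}
with coefficients that do not depend on $\beta$. We call the pieces $D_n$ with $n\not\equiv2\bmod3$ \emph{moving}.

\smallskip
\emph{The bridges} join each $D_n$ to $D_{n+1}$, and each cross piece to the conics $D_{6j+2}$ for the entries $j$ of its pair other than $a_i$.

\smallskip
We call the ends of the bridges and the points $q_i,q_i'$ the \emph{joints} of $Z$. All other points where a piece meets $W$ or $\Pi$ are called \emph{base points}. These are the points on $\Pi$, $\ell$ and $\ell'$, the marked points with $y=2$ or $x=\beta$, and the points $y_j^*$ with $j>N-r$. By construction $F$ vanishes at each of them.

\begin{prop}\label{position}
The parameters can be chosen with $c\neq1$ and such that the following hold.
\begin{enumerate}
\item Every component of $Z$ is smooth. It lies in the smooth locus of one component of $X_0$, and meets the union of the other two transversally at smooth points.
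\item $F$ does not vanish at the joints. At a base point exactly one factor of $F$ vanishes, and it cuts out a smooth curve on the double surface of $X_0$ through that point.
\item Each joint lies on exactly two components of $Z$. The only other intersections are between black pieces on $\ell$ and between white pieces on $\ell'$, and such pieces lie in different planes.
\end{enumerate}
\end{prop}

\begin{proof}
We first put $c=1$ and choose, in this order, a transcendental $\xi$, general $\lambda_0,\lambda_1,\lambda_2$, and a general $\beta$. The conditions (a)--(f) below are open in $c$, so they persist for $c\neq1$ close to $1$.

(a) \emph{Pieces of the same color have different values. No value is $-1$, no black value is $\beta$, and no white value is $2$.} The values that do not depend on $\beta$ are $\xi^j$ for black pieces, and $2\xi^j$ with $j\ge1$ and $\xi^{-a-b}$ for white pieces. For the others see \eqref{back}, noting that $x_{6N+4}$ is not the value of a piece.

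(b) \emph{The marked points of each piece are distinct and lie in $U$, but not on $\ell$ or $\ell'$.} For $c=1$ the last two requirements both say that $1+x+xy\ne0$. If a marked point depends on $\beta$, then exactly one of $x$, $y$, $xy$ is constant, and this constant is not $-1$. So $1+x+xy$ is not constant. The other marked points are $(\xi^a,\xi^{-a-b})$, $(\xi^b,\xi^{-a-b})$, $(\xi^j,2)$ and the zeros of $A$. The latter are simple and avoid any given finite subset of $K$, because $\lambda_0$ is general and $(u_1+u_2+u_3)/v$ is not constant on $K$. The claim follows from this, \eqref{back} and the transcendence of $\xi$.

(c) \emph{The conics are smooth and meet $\ell$ transversally, away from the zeros of $AB_1B_2$.} As $\beta$ varies, the conic $D_{6j+2}$ varies in the pencil through its two points on $\Pi$ and the points $y=2$, $y=y_j^*$ of $K$. None of these four points is on $\ell$. No three are collinear, because $2\xi^jy_j^*\notin\{2,2\xi\}$. For an entry $j$ of a pair this number is $2\xi^{-a}$ or $2\xi^{-b}$, and otherwise it is general. So a general member of the pencil has the stated properties.

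(d) \emph{At a point of a piece on $\Pi$ we have $f\ne0$, and only one factor of $F$ vanishes.} In the coordinates $(u_1:u_2:u_3)$ these points are
\[
 \bigl(x:1:-(1+x)/\gamma_j\bigr),\qquad \bigl(-(1+y):y:1\bigr),\qquad(\beta y:y:1)
\]
for $B_j$, $A$ and $L$ respectively, so $f=u_1u_2u_3\neq0$. The other four factors take the following values, where $\{j,j'\}=\{1,2\}$:
\begin{align*}
 B_j:&\quad (1+x)(1-1/\gamma_j),\quad (1+x)(1-\gamma_{j'}/\gamma_j),\quad x-\beta,\quad 1+2(1+x)/\gamma_j;\\
 A:&\quad \gamma_1-1,\quad \gamma_2-1,\quad y-2,\quad -(1+y+\beta y);\\
 L:&\quad \beta y+y+1,\quad \beta y+y+\gamma_1,\quad \beta y+y+\gamma_2,\quad y-2 .
\end{align*}
Substituting the values of the pieces shows that none of them is zero.

(e) \emph{Assertion (2) holds at the points of the pieces on $W$.} On $W$ we have $L=(x-\beta)u_2$ and $M=(y-2)u_3$. By (a) and (b) these vanish only at the marked points with $x=\beta$ or $y=2$, and there to first order along $K$.

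A black piece meets $\ell$ away from $K$, hence where $vu_3\ne0$. At such a point $M\neq0$, and on $H_1$ the differentials
\[
 df=-vu_3(du_1+du_2),\qquad dL=du_1-\beta\,du_2
\]
are independent. Likewise a white piece meets $\ell'$ where $vu_1\neq0$. There $L\ne0$, and $df=-vu_1(du_2+du_3)$ is independent of $dM=du_2-2\,du_3$.

It remains to treat $A$, $B_1$ and $B_2$. All points in question have $v\neq0$. So general $\lambda_0,\lambda_1,\lambda_2$ take care of the cross pieces and of the marked points that do not depend on $\beta$, apart from the prescribed simple zeros of $A$. Each moving piece varies with $\beta$ in a one-parameter family of lines that does not depend on the $\lambda_j$. We choose the $\lambda_j$ so that the three forms do not vanish where one general member meets $W$. The same then holds for all but finitely many members. This covers all marked points that depend on $\beta$, since the two ends of a bridge coincide for $c=1$.

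There remain the points on $\ell$ or $\ell'$ of the pieces $D_n$ with $n\equiv2\bmod3$. For conics see (c). If $D_n$ is a line, then by \eqref{back} its marked points tend to the two points of $K\cap\Pi$ as $\beta\to\infty$. Its point on $\ell$ or $\ell'$ then tends to $(0:0:1)$ or $(1:0:0)$ in $\Pi$, where $AB_1B_2\ne0$.

(f) \emph{The bridges lie in $U$ and miss the core.} The first claim follows from (a) and (b). For a bridge of the chain, $(x,y)$ varies with $\beta$ along a curve on which $x$, $y$ or $xy$ is constant. None of these functions is constant on the core, so the bridge misses it for general $\beta$. For the other bridges it suffices to consider $\xi=\zeta$, where the core is $C$. Then $(x^k,y^k)$ is $(1,1)$ or $(z(p_i)^k,y(p_i)^k)$. Neither satisfies $y^k=\mu(x^k)$, because $\mu(1)\neq1$ and $z(p_i)^k\ne x(p_i)^k$.

Assertions (1) and (2) now follow. For (3), the components in $W$ are disjoint by (a) and (f). They meet $H_1$ and $H_c$ only in joints, and by (a) and (b) each joint lies in the plane of only one piece. Pieces of the same color can meet only on $\ell$ or $\ell'$ by (a). Pieces of different colors are disjoint by (d).
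\end{proof}

\section{Lifting to the general quintic}\label{lift}

From now on the parameters are as in Proposition \ref{position}. The total space $\sX$ is singular at the base points, so we modify it there.

\begin{lem}\label{model}
There is a crepant resolution $\sY$ of an analytic neighborhood of $Z$ in $\sX$, which is an isomorphism over $t\ne0$, such that the strict transform $\tilde Z$ of $Z$ is a connected curve whose only singularities are nodes at the joints. At a joint there are coordinates $e_1,\dots,e_4$ on $\sY$ with $t=e_1e_2$ and $\tilde Z=\{t=e_3=e_4=0\}$. At all other points of $\tilde Z$ the function $t$ is a submersion. The degree and the arithmetic genus of $\tilde Z$ are
\begin{equation}\label{numbers}
 d=12N+7+15k^2+5h+r,\qquad g=2k^3+3k^2+h .
\end{equation}
\end{lem}

\begin{proof}
The description at the joints follows from Proposition \ref{position}. Near a base point we write $\sX$ as $\theta G=tF$, where $\theta=0$ is the hyperplane containing the piece. By Proposition \ref{position} the differentials of $\theta,G,F$ are independent. So $\sX$ is locally a threefold node times a line, and blowing up the ideal $(G,F)$ gives a small resolution. This ideal is invertible outside the curve $\Gamma=\{t=\theta=G=F=0\}$, which locally meets $Z$ only in the base point. Hence the local blowups glue over a small neighborhood of $Z$.

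As the piece is transversal to $G=0$, its strict transform lies in the chart $F=\tau G$, $\theta=\tau t$. There $t$ is a submersion, and the fiber $t=0$ is a chart of the blowup of the hyperplane along $\Gamma$. Pieces through a common point of $\ell$ or $\ell'$ lie in different planes through that line, so the blowup separates them.

There are $6N+4$ pieces in the chain, of which $2m+2h+r$ are conics. Besides these there are $m+h$ cross pieces, $6N+3+m+2h$ bridges, and the core of degree $m$. This gives $d$. For $k\ge1$ the core is attached to the chain along $2m$ paths, so the dual graph has first Betti number $2m-1+h$. Adding the genus of the core gives $g$. For $k=0$ the Betti number is $h$.
\end{proof}

Thus $\tilde Z$ is a local complete intersection in the fiber $Y_0$ of $\sY$ over $t=0$. Let $\sN$ be its normal bundle in $Y_0$.

\begin{prop}\label{rigid}
$H^0(\sN)=H^1(\sN)=0$.
\end{prop}

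\begin{proof}
The dualizing sheaf of $Y_0$ is trivial, so $\sN$ has rank $2$ and degree $2g-2$. Hence $\chi(\sN)=0$, and it suffices to show that every section $\sigma$ of $\sN$ is zero.

Such a section gives a first order deformation of each component of $Z$ inside its component of $X_0$. At a joint, both branches induce the same tangent vector to the double surface. A base point moves along its curve $\Gamma$, since the deformation comes from the blowup along $\Gamma$. We call a quantity \emph{fixed} if it does not change to first order.

A bridge has trivial normal bundle, so it remains a bridge. Let $D$ be a black piece of degree $e$ in the plane $E$. The image of $\sigma$ in $\sN_{E/H_1}|_D=\sO_D(1)$ vanishes on $D\cap\ell$, so it is a constant multiple of $u_2$. Thus $D$ stays in a plane through $\ell$, and has a well-defined value to first order. The equation of Lemma \ref{plane} is an identity in the coefficients of the curve, so the equation of $D$ continues to hold to first order. If the value and the marked points of $D$ are fixed, then so are its points on $\Pi$. In that case $\sigma|_D$ is a section of $\sO_D(e)$ with $3e>e^2$ zeros, and so it vanishes. All this applies to white pieces as well.

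Now $y_{-1}=2$ is fixed, because this base point stays on $M=0$. By \eqref{forward} all $x_{6j+2}$ and $y_{6j-1}$ are fixed. In particular $x(q_i)=x_{6a_i+2}$ is fixed. By the equation of the cross piece, so is $x(q_i')y(q_i')=1/x_{6b_i+2}$. Lemma \ref{pin} shows that $\sigma$ vanishes on the core.

It follows that the values and marked points of all cross pieces are fixed. So are the marked points $y=2$ and $y=y_j^*$ of all conics. For $j>N-r$ this holds because $y_j^*$ is a simple zero of $A$ on a fixed conic $K$. Finally, $x_{6N+4}=\beta$ is fixed, because this base point stays on $L=0$. The recursion that led to \eqref{back} then fixes all remaining values. Hence $\sigma$ vanishes on all pieces and bridges.
\end{proof}

We use the following standard fact \cite[Section I.2]{Ko}. Suppose that a compact local complete intersection in a fiber of a flat family has a normal bundle with $H^0=H^1=0$. Then the relative Hilbert scheme, or the relative Douady space in the analytic case, is \'etale over the base at that point.

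\begin{thm}\label{main}
Let $g\ge0$ and $d\ge500(g+1)^{2/3}$ be integers. Then a general quintic threefold $X\subset\PP^4_\CC$ contains a smooth connected curve of degree $d$ and genus $g$ whose normal bundle in $X$ has no nonzero section.
\end{thm}

\begin{proof}
First let $d$ and $g$ be as in \eqref{numbers}. By Proposition \ref{rigid}, the curve $\tilde Z$ extends to a flat family of connected curves $Z_t$ in the fibers of $\sY$. Near a joint, the total space of this family is a graph over the $(e_1,e_2)$-plane. So $Z_t$ is smooth for small $t\neq0$. It is a curve of degree $d$ and genus $g$ in the smooth locus of the quintic $X_t$, and its normal bundle has no cohomology by semicontinuity. Therefore the relative Hilbert scheme of the universal quintic is \'etale over the space of quintics at $(Z_t,X_t)$. Smoothness and the vanishing of $H^0$ are open conditions, so a general quintic contains a curve as required.

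Given any $g$, put $g_k=2k^3+3k^2$, choose $k$ with $g_k\le g<g_{k+1}$, and let $h=g-g_k$. Then $0\le h\le6k^2+12k+4$. As $N$ and $r$ vary, \eqref{numbers} yields every degree
\[
 d\ge d_0=159k^2+101h+139 .
\]
We claim that $d_0\le500(g+1)^{2/3}$. The left side is linear in $h$ and the right side is concave, so it suffices to check the two endpoints. For $h=0$ we have $(g+1)^{2/3}\ge\max(k^2,1)$. For the largest $h$ we have $d_0\le765(k+1)^2$ and $g+1\ge2(k+1)^3$, and $765<500\cdot2^{2/3}$.
\end{proof}

\section{The genus bound}\label{genus}

Like Yu in \cite[Lemma 2.5]{Yu2}, we bound the genus by means of a hypersurface of small degree through the curve. Semistability allows us to use one that is singular along the curve.

\begin{prop}\label{bound}
A smooth connected isolated curve $C$ of degree $d$ and genus $g$ on a smooth quintic threefold $X$ satisfies
\[
 g\le1+d\,\bigl\lceil\sqrt{6d/5}\,\bigr\rceil .
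\]
\end{prop}

\begin{proof}
For $n=\lceil\sqrt{6d/5}\,\rceil$ we have
\[
 h^0(\sO_X(n))=\tfrac56(n^3+5n)>nd+1\ge h^0(\sO_C(n)).
\]
So some nonzero section of $\sO_X(n)$ vanishes on $C$, say to order exactly $j\ge1$. Its leading term is a nonzero section of $(S^j\sN_{C/X}^\vee)(n)$.

The bundle $\sN_{C/X}$ has slope $g-1$ and no sections. By Riemann--Roch its line subbundles have degree at most $g-1$, so it is semistable. In characteristic zero, symmetric powers of semistable bundles are semistable \cite[Section 3.2]{HL}. Hence $(S^j\sN_{C/X}^\vee)(n)$ is semistable and has a section, so its slope $nd-j(g-1)$ is nonnegative.
\end{proof}

\begin{cor}
For $d\ge500$, the largest genus of a smooth connected isolated curve of degree $d$ on a general quintic threefold lies between $\lfloor(d/500)^{3/2}\rfloor-1$ and $1+d\lceil\sqrt{6d/5}\,\rceil$. In particular it grows like $d^{3/2}$.
\end{cor}

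\begin{rem}
We have not optimized either constant, and the exact set of pairs $(d,g)$ remains unknown. For $g\le22$ the degree bounds of \cite{Kn} are much better than ours.
\end{rem}

\end{document}
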